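\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[a4paper]{geometry}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PT}{\mathsf{P}}
\newcommand{\PS}{\mathsf{PSPACE}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\blank}{\Box}
\newcommand{\ins}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The word problem in asynchronously automatic groups]{On the word problem in automatic and asynchronously automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

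\begin{abstract}
The word problem of an automatic group can be solved in quadratic time, while the general algorithm for an asynchronously automatic group takes exponential time. A question from 1992 asks whether polynomial time always suffices. We show that an amalgamated product of two free groups of rank two, over a subgroup of finite index, can have $\PS$-complete word problem. Such a group is asynchronously automatic, so the answer is negative unless $\PT=\PS$. The proof turns corridors attached to runs of a two-tape automaton into a model of computation. The same model gives a biautomatic group whose word problem is $\PT$-complete, and for which the quadratic algorithm is essentially optimal under the randomised strong exponential time hypothesis.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Automatic groups were introduced in \cite{ECHLPT} with computation in mind. Finitely many automata recognise a set of normal forms and multiply them by generators, and running one of these automata for each letter of a word solves the word problem in quadratic time. The same algorithm applies to the Cayley automatic groups of Kharlampovich, Khoussainov and Miasnikov \cite{KKM}, whose normal forms are written in an arbitrary alphabet of symbols.

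Allowing the automata to read their two tapes at different speeds gives the larger class of asynchronously automatic groups. It contains the Baumslag--Solitar groups \cite{ECHLPT} and every amalgamated product of two finitely generated free groups over a finitely generated subgroup \cite{BGSS}. Normal forms may now be exponentially long, and the general algorithm takes exponential time. Epstein, Cannon, Holt, Levy, Paterson and Thurston \cite{ECHLPT} asked whether there is always a polynomial time algorithm. The question is recorded as open in the survey of Rees \cite[\S2.2]{Rees}.

Polynomial time algorithms have been found in a number of special cases, usually by storing long words in compressed form. Schleimer \cite{Schleimer} treats free-by-cyclic groups. Lohrey \cite{LohreyHNN} treats ascending HNN extensions of free groups, and graphs of hyperbolic groups with cyclic edge groups. Shen and Ushakov \cite{ShenUshakov} treat HNN extensions of a free group along an automorphism of a normal subgroup of finite index. These results leave open the case of a general amalgam or HNN extension of free groups.

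For automatic groups the corresponding question concerns parallel computation. Cai \cite{Cai} proved that the word problem of a hyperbolic group lies in $\NC^2$, and asked whether an automatic group can have $\PT$-complete word problem. Lohrey \cite{LohreyMonoid} constructed an automatic monoid with this property, leaving the question for groups open.

We answer both questions using corridors which resemble those of Berdinsky, Elder and Taback \cite[Proposition~3.2]{BET}. Given a Cayley automatic group, they place the symbols among the generators, so that a pair of words accepted by a multiplier automaton labels the two sides of a corridor in the Cayley graph. Each state visited by the automaton yields a rung across the corridor, and each transition yields a cell. In their setting the group is given, the cells may be large, and the outcome is an upper bound on the area of loops. We begin with the automaton instead, take its symbols and its states as generators, and impose the cells as relations. A stack of corridors is then the record of a computation, and the outcome is a lower bound on the complexity of the word problem.

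In our main theorem, $f\mapsto\bar f$ is an isomorphism from $F$ to a second copy $\bar F$.

\begin{restatable}[Asynchronously automatic groups]{theoremx}{ThmA}\label{thmA}
There are a subgroup $H$ of finite index in the free group $F$ of rank two, and an automorphism $\varphi$ of $H$ of order two, such that both
\[
G_1=\langle F,\bar F\mid h=\overline{\varphi(h)},\ h\in H\rangle
\quad\text{and}\quad
G_2=\langle F,t\mid tht^{-1}=\varphi(h),\ h\in H\rangle
\]
have $\PS$-complete word problem. In particular, there is an asynchronously automatic group with $\PS$-complete word problem.
\end{restatable}

For synchronous structures we obtain two lower bounds. The hypothesis appearing in the second is recalled in \S\ref{subsec:complexity}.

\begin{restatable}[Automatic groups]{theoremx}{ThmB}\label{thmB}
There is a biautomatic group $\Gamma$, acting simply transitively on the vertices of a product of two regular trees, with the following properties.
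\begin{enumerate}
\item The word problem of $\Gamma$ is $\PT$-complete.
\item If the word problem of $\Gamma$ can be solved in time $O(n^{2-\varepsilon})$ for some $\varepsilon>0$, then the randomised strong exponential time hypothesis is false.
\end{enumerate}
\end{restatable}

Every asynchronously automatic group has word problem in $\PS$ (Proposition~\ref{prop:upper}). Thus all asynchronously automatic groups have polynomial time word problem \emph{if and only if} $\PT=\PS$. Likewise, all automatic groups have word problem in $\NC$ if and only if $\NC=\PT$. It also follows that, unless $\PT=\PS$, the amalgam $G_1$ embeds in no Cayley automatic group.

We draw on the following earlier work.
\begin{itemize}
\item The square complex of an automaton, and its relation to lattices in products of trees, are due to Glasner and Mozes \cite{GlasnerMozes}. The link between bireversible automata and commensurators of free groups goes back to \cite{MNS}.
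\item We simulate Boolean operations by commutators in the symmetric group $S_5$, following Barrington \cite{Barrington}, and products of linear maps by commutators on three registers, following Ben-Or and Cleve \cite{BenOrCleve}.
\item Cai and Furst \cite{CaiFurst} showed that exponentially long products in $S_5$ capture $\PS$. This idea has been applied to automaton groups by W\"achter and Wei\ss\ \cite{WW}, and to compressed word problems by Bartholdi, Figelius, Lohrey and Wei\ss\ \cite{BFLW}.
\end{itemize}

Section~\ref{sec:prelim} collects definitions and the results we quote. In Section~\ref{sec:corridors} we construct $\Gamma$ and prove Proposition~\ref{prop:instruction}, which allows us to compute in it. Section~\ref{sec:systems} shows how one automorphism $\varphi$ can simulate any finite collection of isomorphisms between finitely generated subgroups of a free group. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:thmA} and~\ref{sec:thmB}.

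\section{Automatic and asynchronously automatic groups}\label{sec:prelim}

Background on regular languages and two-tape automata can be found in \cite{ECHLPT}. We write $F(X)$ for the free group on a set $X$, and $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Definitions and upper bounds}

Let $G$ be a group with a finite symmetric generating set $S$, and let $\pi\colon S^*\to G$ be the evaluation map.

\begin{definition}
The group $G$ is \emph{automatic} if there is a regular language $L\subseteq S^*$ with $\pi(L)=G$ such that, for each $s\in S\cup\{1\}$, the relation
\[R_s=\{(u,v)\in L\times L\mid \pi(u)s=\pi(v)\}\]
is accepted by a synchronous two-tape automaton. It is \emph{asynchronously automatic} if the same holds with asynchronous two-tape automata, whose heads need not advance together.
\end{definition}

A \emph{biautomatic} structure is an automatic structure which also has synchronous automata for multiplication on the left. In a \emph{Cayley automatic} structure, $L$ is a regular language over any finite alphabet and $\pi$ is replaced by any bijection $L\to G$.

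\begin{theorem}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item The word problem of an automatic or Cayley automatic group can be solved in quadratic time \cite{ECHLPT,KKM}.
\item An amalgamated product of two finitely generated free groups over a finitely generated subgroup is asynchronously automatic \cite{BGSS}.
\item The fundamental group of a finite nonpositively curved cube complex is biautomatic \cite{NibloReeves}.
\end{enumerate}
\end{theorem}

The next bound is also known; compare \cite{Shapiro}. We include the short argument.

\begin{proposition}\label{prop:upper}
The word problem of an asynchronously automatic group lies in $\PS$.
\end{proposition}

\begin{proof}
Fix $u_0\in L$ with $\pi(u_0)=1$. A nonempty word $s_1\cdots s_n$ is trivial in $G$ exactly when $(u_0,u_0)$ belongs to the composite of the relations $R_{s_1},\dots,R_{s_n}$.

Each $R_s$ is accepted by a nondeterministic automaton in which every transition reads one letter from one tape. The usual product construction gives an automaton for the composite, whose states are $n$-tuples of states. In a transition of the product, either the first automaton reads from its first tape, or the last reads from its second tape, or two consecutive automata read the same letter from the tape they share. We can guess an accepting run on $(u_0,u_0)$ while storing only the current tuple and two positions in $u_0$. This uses nondeterministic linear space, and Savitch's theorem completes the proof.
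\end{proof}

\subsection{Complexity}\label{subsec:complexity}

Hardness for $\PS$ refers to polynomial time reductions, and hardness for $\PT$ to logarithmic space reductions. We use two complete problems. It is $\PS$-complete to decide the truth of a closed quantified Boolean formula in prenex conjunctive normal form \cite{StockmeyerMeyer}. It is $\PT$-complete to evaluate the last gate of a circuit given as a list of gates, each of which is a constant or the NAND of two earlier gates \cite{Ladner}.

The \emph{randomised strong exponential time hypothesis}, which originates in \cite{IP}, asserts that there is no $\delta>0$ such that, for every $k$, satisfiability of $k$-CNF formulas in $N$ variables can be decided with bounded error in time $O(2^{(1-\delta)N})$. We will combine it with the isolation lemma.

\begin{lemma}[Valiant--Vazirani \cite{VV}]\label{lem:VV}
Let $X\subseteq\FF^N$ be nonempty. Choose $k\in\{1,\dots,N+1\}$, and then $k$ affine equations over $\FF$, uniformly and independently at random. With probability $\Omega(1/N)$, exactly one element of $X$ satisfies all the equations.
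\end{lemma}

\subsection{Boolean operations in a finite group}

Our formulas are built from variables using $\neg$ and the binary operations $\wedge$ and $\vee$. By balancing its conjunctions and disjunctions, a CNF formula of size $s$ can be written with depth $O(\log s)$.

\begin{lemma}[Barrington \cite{Barrington}]\label{lem:barrington}
There is a $5$-cycle $\sigma\in S_5$ with the following properties.
\begin{enumerate}
\item For each operation $*\in\{\wedge,\vee,\mathrm{NAND}\}$ there is a product $W_*(g,h)$ of constants from $S_5$ and symbols $g^{\pm1},h^{\pm1}$ such that $W_*(\sigma^a,\sigma^b)=\sigma^{a*b}$ for all $a,b\in\{0,1\}$.
\item Let $\theta$ be a formula of depth $D$ in the variables $x_0,\dots,x_{n-1}$. In time polynomial in $n$ and $4^D$ one can compute a list of at most $4^D$ triples $(i,\alpha,\beta)$, with $\alpha,\beta\in S_5$, such that the following holds for every assignment $x$. If from each triple we select $\alpha$ when $x_i=0$ and $\beta$ when $x_i=1$, then the product of the selected elements, in order, is $\sigma^{\theta(x)}$.
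\end{enumerate}
\end{lemma}

\begin{proof}
The commutator of $(1\,2\,3\,4\,5)$ and $(1\,3\,5\,4\,2)$ is a $5$-cycle $\sigma$. All $5$-cycles are conjugate in $S_5$, so there are $\mu,\nu\in S_5$ with $[\mu\sigma\mu^{-1},\nu\sigma\nu^{-1}]=\sigma$. Put $W_\wedge(g,h)=[\mu g\mu^{-1},\nu h\nu^{-1}]$. Negation is given by $g\mapsto\sigma g^{-1}$, and (1) follows, with four occurrences of $g^{\pm1},h^{\pm1}$ in each $W_*$. For (2), represent the variable $x_i$ by $(i,1,\sigma)$ and use induction on depth, absorbing constants into neighbouring triples.
\end{proof}

\section{Corridors and programs}\label{sec:corridors}

\subsection{The group of an automaton}

Let $\Lambda$ and $Q$ be disjoint finite sets of \emph{symbols} and \emph{states}. In this section an automaton is a set $\mathcal M\subseteq Q\times\Lambda\times\Lambda\times Q$. The transition $(q,x,y,q')$ leads from $q$ to $q'$ while reading $x$ on the first tape and $y$ on the second.

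\begin{definition}
The automaton $\mathcal M$ is \emph{bireversible} if the four maps which send a transition $(q,x,y,q')$ to
\[(q,x),\qquad(q,y),\qquad(q',x),\qquad(q',y)\]
are all bijections $\mathcal M\to Q\times\Lambda$. In that case we set
\[\Gamma_{\mathcal M}=\langle \Lambda\cup Q\mid xq'=qy\text{ for all }(q,x,y,q')\in\mathcal M\rangle .\]
\end{definition}

\begin{lemma}[see \cite{GlasnerMozes}]\label{lem:trees}
The group $\Gamma_{\mathcal M}$ is biautomatic and acts simply transitively on the vertices of a product of two regular trees. The free groups $F(\Lambda)$ and $F(Q)$ embed in $\Gamma_{\mathcal M}$ and intersect trivially.
\end{lemma}

\begin{proof}
The presentation complex has one vertex, and one square for each transition. The four bijections correspond to the four corners of a square. They say that the link of the vertex is the complete bipartite graph on $\Lambda^{\pm1}$ and $Q^{\pm1}$. The universal cover is therefore the product of the Cayley trees of $F(\Lambda)$ and $F(Q)$; see \cite{Wise}. The two factors through the base vertex meet only in that vertex. Biautomaticity follows from Theorem~\ref{thm:known}(3).
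\end{proof}

For $q\in Q$ and $u\in\Lambda^m$ there is a unique run which starts at $q$ and reads $u$ on the first tape. Let $u\cdot q$ be the word it reads on the second tape. Since that word also determines the run, $u\mapsto u\cdot q$ is a permutation of $\Lambda^m$. We obtain a right action of $F(Q)$ on $\Lambda^*$ which preserves length and commutes with taking prefixes. Words in $Q^{\pm1}$, and the elements of $F(Q)$ they represent, will be called \emph{programs}. They are executed from left to right.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.7,yscale=1.2,>=stealth]
\foreach \a/\b/\n in {0/1/0,1/2/1,3/4/{m-1}}{
 \draw[->] (\a,0)--(\b,0) node[midway,below]{$x_{\n}$};
 \draw[->] (\a,1)--(\b,1) node[midway,above]{$y_{\n}$};}
\draw[dotted] (2,0)--(3,0) (2,1)--(3,1);
\foreach \a in {1,2,3}{\draw[->] (\a,0)--(\a,1);}
\draw[->] (0,0)--(0,1) node[midway,left]{$q$};
\draw[->] (4,0)--(4,1) node[midway,right]{$q'$};
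\end{tikzpicture}
\caption{The corridor of a run from $q$ to $q'$ which reads $u=x_0\cdots x_{m-1}$ and $u\cdot q=y_0\cdots y_{m-1}$. Its rungs are the states of the run.}\label{fig:corridor}
\end{figure}

\begin{lemma}\label{lem:corridor}
Let $u\in\Lambda^*$ and $v\in F(Q)$. Then $u\cdot v$ is the unique element $w\in F(\Lambda)$ such that $v^{-1}u\in wF(Q)$ in $\Gamma_{\mathcal M}$.
\end{lemma}

\begin{proof}
The corridor in Figure~\ref{fig:corridor} shows that $uq'=q\,(u\cdot q)$, and hence $q^{-1}uF(Q)=(u\cdot q)F(Q)$. So the map $u\mapsto uF(Q)$ intertwines the action of $q$ with left multiplication by $q^{-1}$. The same then holds for inverses and products of states. Uniqueness follows from $F(\Lambda)\cap F(Q)=1$.
\end{proof}

\subsection{Sweeps}

Let $\Sigma=S_5\times\FF^3$. We call the first component of a symbol in $\Sigma$ its \emph{entry}, and write $\blank=(1,0,0,0)$. A \emph{tape} is a word in $\Sigma^m$ for some $m$, with positions numbered $0,\dots,m-1$. It consists of a sequence of entries and three \emph{tracks} $X_1,X_2,X_3\in\FF^m$. It is \emph{clean} if its tracks are zero.

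\begin{definition}
A \emph{sweep} is a triple $(\chi,f_0,f_1)$, where $\chi\colon\Sigma\to\FF$ is a function and $f_0,f_1$ are permutations of $\Sigma$ with $\chi\circ f_0=\chi\circ f_1=\chi$. Its automaton has the two states $0,1\in\FF$ and the transitions
\[\bigl(q,\ x,\ f_q(x),\ q+\chi(x)\bigr),\qquad q\in\FF,\ x\in\Sigma .\]
\end{definition}

Let $\mathcal M$ be the disjoint union of the automata of all the finitely many sweeps, and let $Q$ be its set of states. Add one further symbol $\#$, with a transition $(q,\#,\#,q)$ for each $q\in Q$. From now on $\Lambda=\Sigma\cup\{\#\}$ and $\Gamma=\Gamma_{\mathcal M}$.

\begin{lemma}\label{lem:test}
The automaton $\mathcal M$ is bireversible. For a tape $u$ and a program $v$, we have $u\cdot v=u$ if and only if $[u^{-1}v^{-1}u,\#]=1$ in $\Gamma$.
\end{lemma}

\begin{proof}
Consider one sweep. Since $f_q$ is a permutation, each of $(q,x)$ and $(q,y)$ determines exactly one transition. Since $q=q'+\chi(x)=q'+\chi(y)$, so does each of $(q',x)$ and $(q',y)$. The transitions involving $\#$ clearly have the same property.

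By Lemma~\ref{lem:corridor} we have $u^{-1}v^{-1}u=wv'$, where $w=u^{-1}(u\cdot v)\in F(\Sigma)$ and $v'\in F(Q)$. The generator $\#$ commutes with $F(Q)$, so the commutator in question equals $[w,\#]$. This element of the free group $F(\Lambda)$ is trivial exactly when $w=1$.
\end{proof}

When we use a sweep as a program of length one, we mean its state $0$. It applies $f_q$ at position $j$, where $q$ is the sum of $\chi$ over the positions before $j$.

\subsection{Instructions}

A single sweep has no way of telling which position it is reading. A short program, however, can single out any residue class modulo a power of two.

\begin{lemma}\label{lem:marks}
Let $p\geq2$ be a power of two, let $0\leq r<p$ and let $b\in\{1,2,3\}$. There is a program of length at most $4p^3$ which, on every tape of every length, flips the bits of $X_b$ at the positions congruent to $r$ modulo $p$ and changes nothing else. It can be computed in space $O(\log p)$.
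\end{lemma}

\begin{proof}
Let $J$ be the linear map given by $(JX)(j)=\sum_{i<j}X(i)$, and let $\mathbf 1$ be the vector of ones. For distinct $a,b\in\{1,2,3\}$ and $k\geq0$, consider the operations
\[C_a\colon X_a\mapsto X_a+\mathbf 1,\qquad D_{ab}^{k}\colon X_b\mapsto X_b+J^kX_a ,\]
which leave the entries and the other tracks unchanged. The operations $C_a$ and $D^0_{ab}$ are sweeps with $\chi=0$. The operation $D^1_{ab}$ is the sweep in which $\chi$ is the $a$th bit and $f_q$ adds $q$ to the $b$th bit.

Let $c$ be the index different from $a$ and $b$. Reading from left to right, we have
\[D_{ab}^{k+l}=D_{ac}^{k}\,D_{cb}^{l}\,D_{ac}^{k}\,D_{cb}^{l}.\]
Indeed, the right side restores $X_c$, and adds $J^l(X_c+J^kX_a)+J^lX_c$ to $X_b$. Halving exponents repeatedly, we obtain a program of length at most $p^2$ for each $D^k_{ab}$ with $k<p$. Then $C_aD^k_{ab}C_aD^k_{ab}$ is a program of length at most $4p^2$ whose only effect is to add $J^k\mathbf 1$ to $X_b$.

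By induction on $k$ we have $(J^k\mathbf 1)(j)=\binom jk$ modulo $2$. For $k<p$ this depends only on $j$ modulo $p$, by Lucas's theorem. For $0\leq j<p$, the integer
\[\sum_{k<p}\binom jk\binom kr=\binom jr2^{\,j-r}\]
is odd exactly when $j=r$. So we obtain the required program by adding $J^k\mathbf 1$ to $X_b$ for each $k<p$ with $\binom kr$ odd.

The recursion has depth at most $\log_2p$. To traverse it we store the current branch, at two bits per level, and recompute the exponent and the track indices from this branch. The parity of $\binom kr$ is given by Lucas's theorem. Hence space $O(\log p)$ suffices.
\end{proof}

\begin{definition}
Let $p\geq 2$ be a power of two. An \emph{instruction of modulus $p$} is a quadruple $\ins{I,r;\alpha,\beta}$, where $I$ is a set of at most two residues modulo $p$, where $r\notin I$ is a further residue, and where $\alpha,\beta\in S_5$. It acts on a clean tape as follows. For each position $j\equiv r$, count the positions $i<j$ whose residue lies in $I$ and whose entry is nontrivial. Multiply the entry at $j$ on the right by $\alpha$ if this count is even, and by $\beta$ if it is odd.
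\end{definition}

An instruction does not alter the entries which it counts, so it permutes the clean tapes of each length. We abbreviate $\ins{\emptyset,r;\alpha,\alpha}$ to $\ins{r;\alpha}$.

\begin{proposition}\label{prop:instruction}
For every instruction of modulus $p$ there is a program of length at most $25p^3$, computable in space $O(\log p)$, which agrees with the instruction on all clean tapes of all lengths.
\end{proposition}

\begin{proof}
Use Lemma~\ref{lem:marks} to mark the residues in $I$ on the first track, and the residue $r$ on the second. Next apply the following sweep. Let $\chi(x)=1$ exactly when the first bit of $x$ is $1$, its second bit is $0$ and its entry is nontrivial. On symbols whose second bit is $1$, let $f_0$ and $f_1$ multiply the entry on the right by $\alpha$ and $\beta$ respectively, and let them fix all other symbols. These permutations preserve $\chi$. Since $r\notin I$, the state on reaching position $j$ is the parity of the count in the definition, so the entries change as required. Finally, repeat the marking programs to erase the marks. The total length is at most $6\cdot4p^3+1\leq25p^3$.
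\end{proof}

We identify each instruction with this program. On clean tapes, the inverse program carries out the inverse permutation.

\section{Substitution systems}\label{sec:systems}

\begin{definition}\label{def:system}
A \emph{substitution system} consists of a finitely generated free group $E$, injective homomorphisms $\psi_i\colon A_i\to E$ for $1\leq i\leq k$, defined on finitely generated subgroups of $E$, and finitely generated subgroups $K\leq E_0\leq E$ such that $K$ has finite index in $E_0$. A group containing $E$ \emph{realises} the system if it has elements $t_1,\dots,t_k,s$ such that
\begin{enumerate}
\item $t_iat_i^{-1}=\psi_i(a)$ for all $i$ and all $a\in A_i$;
\item an element $w\in E_0$ commutes with $s$ if and only if $w\in K$.
\end{enumerate}
\end{definition}

We use Marshall Hall's theorem in the following form \cite{Hall,Stallings}. Let $M$ be a finitely generated subgroup of a finitely generated free group $F$, and let $Y\subseteq F\setminus M$ be finite. Then $M$ is a free factor of a subgroup of finite index in $F$ which is disjoint from $Y$.

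\begin{proposition}\label{prop:realise}
For every substitution system there are $H$ and $\varphi$ such that both groups $G_1$ and $G_2$ displayed in Theorem~\ref{thmA} realise the system. Here $H$ has finite index in the free group $F$ of rank two, and $\varphi$ is an automorphism of $H$ of order two.
\end{proposition}

\begin{proof}
We may assume that $E$ is nontrivial. Add to the system the identity map $\psi_0$, with domain $A_0=E$. Let $C=\{c,c_0,\dots,c_k,d_0,\dots,d_k\}$ be a set of new letters, and embed $E*F(C)$ in $F$. The conjugates of $E$ by the letters of $C$ generate their free product. Consequently the subgroups
\[cKc^{-1},\qquad c_iA_ic_i^{-1},\qquad d_i\psi_i(A_i)d_i^{-1}\qquad(0\leq i\leq k)\]
generate their free product $M$, and $M\cap cEc^{-1}=cKc^{-1}$.

Let $R$ be a finite set of representatives for the cosets of $K$ in $E_0$ other than $K$ itself. Hall's theorem gives a subgroup $H=M*M'$ of finite index in $F$ which is disjoint from $cRc^{-1}$. Therefore
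\begin{equation}\label{eq:membership}
\text{for }w\in E_0,\qquad cwc^{-1}\in H\iff w\in K.
\end{equation}
Define $\varphi$ on the free factors of $H$ as follows. It fixes $cKc^{-1}$ and $M'$ pointwise, and for $a\in A_i$ it interchanges $c_iac_i^{-1}$ with $d_i\psi_i(a)d_i^{-1}$. Since each $\psi_i$ is injective, this defines an automorphism of order two.

In $G_2$, put $t_i=d_i^{-1}tc_i$ and $s=c^{-1}tc$. Condition (1) holds by the definition of $\varphi$, and $s$ commutes with $K$. If $w\in E_0\setminus K$, then
\[sws^{-1}=c^{-1}t\,(cwc^{-1})\,t^{-1}c\]
lies outside $F$, by \eqref{eq:membership} and Britton's lemma. This proves (2).

In $G_1$, put $r_i=\bar d_i^{\,-1}c_i$. Then $r_iar_i^{-1}=\overline{\psi_i(a)}$ for $a\in A_i$, and in particular $r_0ar_0^{-1}=\bar a$ for all $a\in E$. So $t_i=r_0^{-1}r_i$ satisfies (1). Put $s=r_0^{-1}\bar c^{\,-1}c$. For $w\in E_0$, the equation $sws^{-1}=w$ is equivalent to
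\[cwc^{-1}=\overline{cwc^{-1}}.\]
This holds when $w\in K$, because $\varphi$ fixes $cwc^{-1}$. When $w\notin K$ it fails, because the left side lies in $F\setminus H$ by \eqref{eq:membership}, while $F\cap\bar F=H$ in $G_1$.
\end{proof}

We will want to apply endomorphisms which are not injective. The next lemma makes them injective at the cost of two extra letters.

\begin{lemma}\label{lem:lift}
Let $E=F(Z)*F(e_0,e_1)$ with $Z$ finite, and let $\rho\colon E\to F(Z)$ be the retraction which deletes $e_0$ and $e_1$. For every endomorphism $\eta$ of $F(Z)$ there is an injective endomorphism $\hat\eta$ of $E$ such that $\rho\hat\eta=\eta\rho$ and $\hat\eta(E)\leq\langle\eta(Z),e_0,e_1\rangle$.
\end{lemma}

\begin{proof}
Fix an injective homomorphism $\iota\colon E\to F(e_0,e_1)$. Define $\hat\eta(y)=\eta(y)\iota(y)$ for $y\in Z$, and $\hat\eta(e_i)=\iota(e_i)$. Following $\hat\eta$ by the retraction which deletes $Z$ gives $\iota$, so $\hat\eta$ is injective. The other two claims are checked on generators.
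\end{proof}

\section{Lower bounds for asynchronously automatic groups}\label{sec:thmA}

We evaluate a quantified formula by running an exponentially long program on a short tape. The program can be generated by polynomially many substitutions. Its effect can be tested by polynomially many more, one for each position on the tape. In terms of Figure~\ref{fig:corridor}, we cross a very tall stack of corridors from left to right.

\begin{proposition}\label{prop:QBF}
There are a substitution system, an element $z\in E$ and a polynomial time algorithm with the following property. Given a closed quantified Boolean formula $\Psi$ in prenex conjunctive normal form, the algorithm outputs indices $i_1,\dots,i_N$ such that
\[w=\psi_{i_N}(\cdots\psi_{i_1}(z)\cdots)\]
is defined and lies in $E_0$, and such that $w\in K$ if and only if $\Psi$ is false.
\end{proposition}

\begin{proof}
\emph{Step 1: the system.} Let $E=F(Q\cup\{z,z'\})$, where $z$ and $z'$ are new letters, and let $E_0=F(Q)$. Let $K$ be the stabiliser in $F(Q)$ of the one-letter tape $\blank$. It has finite index, so it is finitely generated.

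If $v\in K$, then Lemma~\ref{lem:corridor} shows that the element
\[\kappa(v)=\blank^{-1}v\,\blank\]
of $\Gamma$ lies in $F(Q)$. Thus $\kappa\colon K\to F(Q)$ is an injective homomorphism. For any tape $u$ we have $v^{-1}\blank u=\blank\,\kappa(v)^{-1}u$ in $\Gamma$, so the same lemma gives
\begin{equation}\label{eq:section}
(\blank u)\cdot v=\blank\,\bigl(u\cdot\kappa(v)\bigr)\qquad(v\in K).
\end{equation}

Let $e_0,e_1\in Q$ be the two states of the sweep $(0,\mathrm{id},\mathrm{id})$. They act trivially on tapes, so deleting them from a program does not change its effect. Let $Z$ consist of the remaining generators of $E$. Call an endomorphism of $F(Z)$ \emph{elementary} if it fixes every letter other than $z,z'$, and sends each of $z,z'$ to a word of length at most two. There are finitely many of these. The maps $\psi_i$ of our system are $\kappa$ and the lifts $\hat\eta$ of the elementary endomorphisms given by Lemma~\ref{lem:lift}. None of this depends on $\Psi$.

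\smallskip\noindent
\emph{Step 2: a long program.} Write
\[\Psi=\mathsf Q_0x_0\cdots\mathsf Q_{n-1}x_{n-1}\ \theta(x_0,\dots,x_{n-1}).\]
Let $\theta_i$ be the Boolean function $\mathsf Q_ix_i\cdots\mathsf Q_{n-1}x_{n-1}\,\theta$, regarded as a function of all $n$ variables. Then $\theta_n=\theta$, and $\theta_0$ is constant and equal to the truth value of $\Psi$. Moreover
\begin{equation}\label{eq:quantifier}
\theta_i(x)=\theta_{i+1}(x)*_i\theta_{i+1}(x^{(i)}),
\end{equation}
where $x^{(i)}$ is $x$ with its $i$th coordinate flipped, and $*_i$ is $\wedge$ or $\vee$ according as $\mathsf Q_i$ is $\forall$ or $\exists$.

We use instructions whose modulus is the least power of two exceeding $n$. Fix a transposition $\tau\in S_5$. For $x\in\{0,1\}^n$ and $\gamma\in S_5$, let $u(x,\gamma)$ be the clean tape of length $n+1$ with entries
\[\tau^{x_0},\ \dots,\ \tau^{x_{n-1}},\ \gamma .\]
Say that a program $v$ \emph{computes} a function $f\colon\{0,1\}^n\to S_5$ if $u(x,\gamma)\cdot v=u(x,\gamma f(x))$ for all $x$ and $\gamma$. The following facts are immediate from the definitions.
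\begin{itemize}
\item Products and inverses of programs compute the pointwise products and inverses of the corresponding functions.
\item The instruction $\ins{n;\alpha}$ computes the constant $\alpha$. For $i<n$, the instruction $\ins{\{i\},n;\alpha,\beta}$ computes the function equal to $\alpha$ when $x_i=0$ and to $\beta$ when $x_i=1$.
\item For $i<n$, the instruction $T_i=\ins{i;\tau}$ sends $u(x,\gamma)$ to $u(x^{(i)},\gamma)$. So if $v$ computes $f$, then $T_ivT_i$ computes $x\mapsto f(x^{(i)})$.
\end{itemize}
By Lemma~\ref{lem:barrington}(2) and Proposition~\ref{prop:instruction}, we can construct in polynomial time a program $V_n$ which computes $\sigma^{\theta}$. For $i<n$ let
\[w_i(z)=W_{*_i}(z,\,T_izT_i),\]
with each constant $\alpha$ in $W_{*_i}$ replaced by the instruction $\ins{n;\alpha}$. This is a word of polynomial length. After deleting any occurrences of $e_0$ and $e_1$, the words $V_n$ and $w_i(z)$ involve only letters of $Z\setminus\{z'\}$.

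Define $V_i=w_i(V_{i+1})$ for $i=n-1,\dots,0$. By Lemma~\ref{lem:barrington}(1) and \eqref{eq:quantifier}, the program $V_i$ computes $\sigma^{\theta_i}$. Now $\blank^{n+1}=u(0,1)$. Hence $V_0$ preserves the first $n$ letters of $\blank^{n+1}$, and it fixes this tape exactly when $\Psi$ is false.

\smallskip\noindent
\emph{Step 3: generating the program.} The element $V_0$ is obtained from $z$ by applying, in this order, the substitutions
\[z\mapsto w_0(z),\quad\dots,\quad z\mapsto w_{n-1}(z),\quad z\mapsto V_n .\]
On words which do not involve $z'$, any one of these substitutions $z\mapsto y_1\cdots y_m$ agrees with the sequence of elementary endomorphisms
\[z\mapsto z',\quad z'\mapsto y_1z',\quad\dots,\quad z'\mapsto y_mz',\quad z'\mapsto1,\]
each of which fixes all letters other than the one shown. At the very end, apply the elementary endomorphism which deletes both $z$ and $z'$; it does not change $V_0$. We have thus constructed, in polynomial time, elementary endomorphisms $\eta_1,\dots,\eta_l$ with $\eta_l\cdots\eta_1(z)=V_0$.

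Put $V=\hat\eta_l\cdots\hat\eta_1(z)$. By Lemma~\ref{lem:lift} and the choice of $\eta_l$, we have $V\in F(Q)$ and $\rho(V)=V_0$. So $V$ has the same effect on tapes as $V_0$.

\smallskip\noindent
\emph{Step 4: testing the program.} The program $V$ fixes $\blank^n$. By \eqref{eq:section} and induction on $j\leq n$, the element $\kappa^j(V)$ is defined and fixes $\blank^{n-j}$; in particular it lies in $K$ when $j<n$. Let $w=\kappa^n(V)\in E_0$. Applying \eqref{eq:section} $n$ times gives
\[\blank^{n+1}\cdot V=\blank^n\,(\blank\cdot w).\]
So $w\in K$ if and only if $V$ fixes $\blank^{n+1}$, that is, if and only if $\Psi$ is false. The algorithm outputs the indices of $\hat\eta_1,\dots,\hat\eta_l$, followed by $n$ copies of the index of $\kappa$.
\end{proof}

It remains to combine this with Section~\ref{sec:systems}.

\ThmA*

\begin{proof}
Apply Proposition~\ref{prop:realise} to the system of Proposition~\ref{prop:QBF}, and let $G$ be either $G_1$ or $G_2$. Fix words representing $z,s,t_1,\dots,t_k$ over a finite generating set of $G$. Given $\Psi$, compute $i_1,\dots,i_N$ and let $y=t_{i_N}\cdots t_{i_1}$. By Definition~\ref{def:system}(1) we have $yzy^{-1}=w$ in $G$. By Definition~\ref{def:system}(2),
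\[[s,\,yzy^{-1}]=1\text{ in }G\iff\Psi\text{ is false}.\]
The word on the left has length $O(N)$. Since $\PS$ is closed under complement, the word problem of $G$ is $\PS$-hard.

The group $G_1$ is asynchronously automatic by Theorem~\ref{thm:known}(2), so its word problem lies in $\PS$ by Proposition~\ref{prop:upper}. For $G_2$, the substitution $t=b^{-1}a$ shows that
\[G_2*\mathbb Z\cong\langle F,a,b\mid aha^{-1}=b\varphi(h)b^{-1},\ h\in H\rangle .\]
This is the amalgamated product of the free groups $F*\langle a\rangle$ and $F*\langle b\rangle$ over their finitely generated subgroups $F*aHa^{-1}$ and $F*bHb^{-1}$. Its word problem, and hence that of $G_2$, lies in $\PS$ for the same reason.
\end{proof}

\begin{remark}
Step 2 describes $V_0$ by a straight-line program of polynomial size. Together with Lemma~\ref{lem:test}, this shows that the compressed word problem of the biautomatic group $\Gamma$ is $\PS$-hard.
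\end{remark}

\section{Lower bounds for automatic groups}\label{sec:thmB}

Here the programs are written out in full, and Lemma~\ref{lem:test} converts them directly into instances of the word problem. The first part uses Bennett's method of undoing a computation \cite{Bennett}. The second splits the variables of a formula into two halves, as in Williams \cite{Williams}. It relies on the fact that the length bound in Proposition~\ref{prop:instruction} does not depend on the length of the tape.

\ThmB*

\begin{proof}
Let $\Gamma$ be the group of Section~\ref{sec:corridors}. Lemma~\ref{lem:trees} gives the action and the biautomatic structure, and the word problem lies in $\PT$ by Theorem~\ref{thm:known}(1).

\smallskip\noindent
\emph{(1)} Consider a circuit with gates $0,\dots,m-1$, and let $b_j$ be the value of gate $j$. We use the tape $u=\blank^{m+1}$, and instructions whose modulus is the least power of two exceeding $m$.

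If gate $j$ is a constant, let $U_j=\ins{j;\sigma^{b_j}}$. If it is the NAND of gates $i,i'<j$, obtain $U_j$ from $W_{\mathrm{NAND}}(g,h)$ by replacing
\[g^{\pm1}\ \text{ by }\ \ins{\{i\},j;1,\sigma^{\pm1}},\qquad h^{\pm1}\ \text{ by }\ \ins{\{i'\},j;1,\sigma^{\pm1}},\]
and each constant $\alpha$ by $\ins{j;\alpha}$. Let $U=U_0\cdots U_{m-1}$. By induction on $j$, the tape $u\cdot U$ has entry $\sigma^{b_j}$ at each position $j<m$. Put
\[v=U\,\ins{\{m-1\},m;1,\sigma}\,U^{-1}.\]
The instructions in $U$ neither count nor alter the entry at position $m$. So $u\cdot v$ consists of $\blank^m$ followed by a symbol with entry $\sigma^{b_{m-1}}$ and zero bits. By Lemma~\ref{lem:test}, the word $[u^{-1}v^{-1}u,\#]$ is trivial in $\Gamma$ exactly when $b_{m-1}=0$. By Proposition~\ref{prop:instruction} this word can be computed in logarithmic space. As $\PT$ is closed under complement, the word problem is $\PT$-hard.

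\smallskip\noindent
\emph{(2)} Suppose that the word problem can be solved in time $O(n^{2-\varepsilon})$, where we may assume $\varepsilon<1$. Let $\theta(a,b)$ be a formula in $N=2d$ variables, with $a,b\in\{0,1\}^d$. Assume that it has size at most $s$ and depth $O(\log s)$, where $s\geq N$. Let $p$ be the least power of two exceeding $2d$.

Form a clean tape $u$ from $2^d$ blocks of length $p$, one for each $b\in\{0,1\}^d$. In the block of $b$, positions $k$ and $d+1+k$ both have entry $\sigma^{b_k}$, for $0\leq k<d$. All other entries are trivial. Consider the instruction
\[\ins{\{k,\,d+1+k\},\,d;\ \alpha,\beta}\]
of modulus $p$, at position $d$ of the block of $b$. Each earlier block contributes $0$ or $2$ to the count, and the block of $b$ contributes $b_k$. So, simultaneously in every block, the entry at position $d$ is multiplied by $\alpha$ if $b_k=0$ and by $\beta$ if $b_k=1$.

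Take the list of triples given by Lemma~\ref{lem:barrington}(2) for $\theta$. For a fixed $a$, replace each triple which queries a coordinate of $b$ by the instruction just described. Replace each triple which queries a coordinate of $a$ by $\ins{d;\alpha}$ or $\ins{d;\beta}$, according to the value of that coordinate. The resulting program multiplies the entry at position $d$ in the block of $b$ by $\sigma^{\theta(a,b)}$. Let $v$ be the concatenation of these programs over all $a$. In $u\cdot v$ that entry is $\sigma^{N_b}$, where
\[N_b=|\{a\mid\theta(a,b)=1\}| ,\]
and the rest of the block is unchanged.

Hence $u\cdot v=u$ if $\theta$ is unsatisfiable, while $u\cdot v\neq u$ if $\theta$ has exactly one satisfying assignment. The word $[u^{-1}v^{-1}u,\#]$ has length $2^ds^{O(1)}$ and can be written down in time $2^ds^{O(1)}$. By Lemma~\ref{lem:test} we can therefore distinguish the two cases in time
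\[2^{(2-\varepsilon)d}s^{O(1)}=2^{(1-\varepsilon/2)N}s^{O(1)}.\]

Now take any CNF formula, adding a dummy variable if necessary so that $N$ is even. Conjoin it with the random equations of Lemma~\ref{lem:VV}. Each equation is expressed by a formula of size $O(N^2)$ and depth $O(\log N)$ in the same variables, so the procedure above applies. An unsatisfiable formula remains unsatisfiable, and a satisfiable one acquires a unique solution with probability $\Omega(1/N)$. Repeat this $O(N)$ times, and accept if $u\cdot v\neq u$ in some trial. This decides satisfiability with bounded error. For each fixed $k$, a $k$-CNF formula without repeated clauses has size polynomial in $N$, so the running time is $O(2^{(1-\varepsilon/3)N})$. This contradicts the randomised strong exponential time hypothesis.
\end{proof}

\section{Conclusion}

Theorems~\ref{thmA} and~\ref{thmB} show that the general upper bounds for the word problem, namely $\PS$ for asynchronously automatic groups and $\PT$ for automatic groups, are both attained. The first is attained already by amalgams of free groups over subgroups of finite index. Our methods leave the following questions open.
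\begin{enumerate}
\item Can one exhibit an asynchronously automatic group which is not Cayley automatic, without any assumption from complexity theory?
\item The subgroup $H$ in Theorem~\ref{thmA} has very large index. How small can this index be?
\item Does Theorem~\ref{thmB}(2) hold for the deterministic strong exponential time hypothesis? Randomness enters our proof only through Lemma~\ref{lem:VV}.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Barrington} D.~A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$, \emph{J. Comput. System Sci.} 38 (1989), 150--164.

\bibitem{BFLW} L.~Bartholdi, M.~Figelius, M.~Lohrey and A.~Wei\ss, Groups with ALOGTIME-hard word problems and PSPACE-complete compressed word problems, \emph{ACM Trans. Comput. Theory} 14 (2022).

\bibitem{BGSS} G.~Baumslag, S.~M. Gersten, M.~Shapiro and H.~Short, Automatic groups and amalgams, \emph{J. Pure Appl. Algebra} 76 (1991), 229--316.

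\bibitem{BenOrCleve} M.~Ben-Or and R.~Cleve, Computing algebraic formulas using a constant number of registers, \emph{SIAM J. Comput.} 21 (1992), 54--58.

\bibitem{Bennett} C.~H. Bennett, Logical reversibility of computation, \emph{IBM J. Res. Develop.} 17 (1973), 525--532.

\bibitem{BET} D.~Berdinsky, M.~Elder and J.~Taback, On the geometry of Cayley automatic groups, \emph{Internat. J. Algebra Comput.} 32 (2022), 383--409.

\bibitem{Cai} J.-Y. Cai, Parallel computation over hyperbolic groups, in \emph{Proceedings of the 24th ACM Symposium on Theory of Computing} (1992), 106--115.

\bibitem{CaiFurst} J.-Y. Cai and M.~Furst, PSPACE survives constant-width bottlenecks, \emph{Internat. J. Found. Comput. Sci.} 2 (1991), 67--76.

\bibitem{ECHLPT} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson and W.~P. Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, 1992.

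\bibitem{GlasnerMozes} Y.~Glasner and S.~Mozes, Automata and square complexes, \emph{Geom. Dedicata} 111 (2005), 43--64.

\bibitem{Hall} M.~Hall, Jr., Coset representations in free groups, \emph{Trans. Amer. Math. Soc.} 67 (1949), 421--432.

\bibitem{IP} R.~Impagliazzo and R.~Paturi, On the complexity of $k$-SAT, \emph{J. Comput. System Sci.} 62 (2001), 367--375.

\bibitem{KKM} O.~Kharlampovich, B.~Khoussainov and A.~Miasnikov, From automatic structures to automatic groups, \emph{Groups Geom. Dyn.} 8 (2014), 157--198.

\bibitem{Ladner} R.~E. Ladner, The circuit value problem is log space complete for P, \emph{SIGACT News} 7 (1975), 18--20.

\bibitem{LohreyMonoid} M.~Lohrey, Decidability and complexity in automatic monoids, \emph{Internat. J. Found. Comput. Sci.} 16 (2005), 707--722.

\bibitem{LohreyHNN} M.~Lohrey, Complexity of word problems for HNN-extensions, \emph{J. Comput. System Sci.} 135 (2023), 145--157.

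\bibitem{MNS} O.~Macedo\'nska, V.~Nekrashevych and V.~Sushchansky, Commensurators of groups and reversible automata, \emph{Dopov. Nats. Akad. Nauk Ukr.} (2000), no.~12, 36--39.

\bibitem{NibloReeves} G.~A. Niblo and L.~D. Reeves, The geometry of cube complexes and the complexity of their fundamental groups, \emph{Topology} 37 (1998), 621--633.

\bibitem{Rees} S.~Rees, The development of the theory of automatic groups, arXiv:2205.14911 (2022).

\bibitem{Schleimer} S.~Schleimer, Polynomial-time word problems, \emph{Comment. Math. Helv.} 83 (2008), 741--765.

\bibitem{Shapiro} M.~Shapiro, A note on context-sensitive languages and word problems, \emph{Internat. J. Algebra Comput.} 4 (1994), 493--497.

\bibitem{ShenUshakov} H.~Shen and A.~Ushakov, HNN extensions of free groups with equal associated subgroups of finite index: polynomial time word problem, arXiv preprint (2025).

\bibitem{Stallings} J.~R. Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983), 551--565.

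\bibitem{StockmeyerMeyer} L.~J. Stockmeyer and A.~R. Meyer, Word problems requiring exponential time, in \emph{Proceedings of the 5th ACM Symposium on Theory of Computing} (1973), 1--9.

\bibitem{VV} L.~G. Valiant and V.~V. Vazirani, NP is as easy as detecting unique solutions, \emph{Theoret. Comput. Sci.} 47 (1986), 85--93.

\bibitem{WW} J.~Ph. W\"achter and A.~Wei\ss, An automaton group with PSPACE-complete word problem, \emph{Theory Comput. Syst.} 67 (2023), 178--218.

\bibitem{Williams} R.~Williams, A new algorithm for optimal 2-constraint satisfaction and its implications, \emph{Theoret. Comput. Sci.} 348 (2005), 357--365.

\bibitem{Wise} D.~T. Wise, Complete square complexes, \emph{Comment. Math. Helv.} 82 (2007), 683--724.

\end{thebibliography}

\end{document}
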